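\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\CT}{CT}

\title[Identities for all $\mathcal W_n$ minimal models]{Shifted Bailey pairs and Rogers-Ramanujan type identities for all $\mathcal W_n$ minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We combine shifted Bailey pairs of type $A_{n-1}$ with a change of base to obtain Rogers-Ramanujan type identities for the minimal models $\mathcal W_n(p,p')$, for all $n$, $p$ and $p'$. In particular, every vacuum character has an explicit subtraction-free expansion, in which no continued fraction appears. We also prove the six affine Jacobi-Trudi identities conjectured by Warnaar.
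\end{abstract}

\maketitle

\section{Introduction}

The Rogers-Ramanujan identities
\begin{equation*}
\sum_{k\geq0}\frac{q^{k^2+ak}}{(1-q)\cdots(1-q^k)}=\prod_{j\geq0}\frac{1}{(1-q^{5j+1+a})(1-q^{5j+4-a})},\qquad a\in\{0,1\},
\end{equation*}
compute the two characters of the Virasoro minimal model $M(2,5)$. Since the work of Kedem, Klassen, McCoy and Melzer \cite{KKMM}, one asks for a similar subtraction-free multisum, called a fermionic formula, for every minimal model. For the Virasoro algebra $\mathcal W_2$ the answer is known \cite{BMS,We}, and it is governed by the continued fraction of $p'/p$.

For the models $\mathcal W_n(p,p')$ with $n\geq3$, work has concentrated on two boundary families. The unitary case $p'=p+1$ was treated by Schilling and Shimozono \cite{SS2}. The case $p=n$ contains the higher rank Andrews-Gordon identities: see \cite{ASW,W1,W2} for $n=3$, and \cite{GOW,HLO} for arbitrary $n$. To our knowledge no fermionic formula was available for general $(p,p')$, even when $n=3$. We give one for all $n$, $p$ and $p'$.

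We use the notation $(a;q)_k=\prod_{j=0}^{k-1}(1-aq^j)$ and $(a,b;q)_k=(a;q)_k(b;q)_k$. The binomial coefficient $\qb{v+m}{m}_q$ equals $(q;q)_{v+m}/(q;q)_v(q;q)_m$ for $v,m\geq0$, and is zero if $m<0$. Fix $n\geq2$. For $\la\in\Z^n$ put $|\la|=\sum_i\la_i$ and $\|\la\|^2=\langle\la,\la\rangle=\sum_i\la_i^2$. Let
$$Q=\{y\in\Z^n:|y|=0\},\qquad \rho=(n-1,\dots,1,0),$$
$$\D=\{\la\in\Z^n:\la_1\geq\dots\geq\la_n\},\qquad\D_\ell=\{\la\in\D:\la_1-\la_n\leq\ell\},$$
and for $\la\in\D$ write
$$(t)_\la=\prod_{a=1}^{n-1}(t;t)_{\la_a-\la_{a+1}}.$$

Given integers $n\leq p<p'$, we set
\begin{equation}\label{param}
\ell=p-n,\qquad k=p'-n,\qquad d=p'-p,\qquad t=q^d.
\end{equation}
For $\xi\in\D_\ell$ and $\sigma\in\D_k$, put $r=\xi+\rho$, $s=\sigma+\rho$ and
\begin{equation}\label{chi}
\chi^{p,p'}_{\xi,\sigma}(q)=\frac{1}{(q;q)_\infty^{n-1}}\sum_{y\in Q}\sum_{w\in S_n}\sgn(w)\,q^{\frac{pp'}{2}\|y\|^2+\langle y,\,p'r-p\,ws\rangle+\langle r,\,s-ws\rangle}.
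\end{equation}
When $p$ and $p'$ are coprime, these are the normalized characters of $\mathcal W_n(p,p')$ \cite{FKW,FW}, and $\xi=\sigma=0$ gives the vacuum character. We shall not need coprimality. Finally, to a sequence $\la^{(0)},\la^{(1)},\dots$ in $\D$ we attach the integers
\begin{equation}\label{vm}
v^{(j)}_a=\la^{(j)}_a-\la^{(j)}_{a+1},\qquad m^{(j)}_a=\sum_{i=1}^a\big(\la^{(j-1)}_i-2\la^{(j)}_i+\la^{(j+1)}_i\big).
\end{equation}
The simplest form of our main result is the following.

\begin{Theorem}\label{main}
For all integers $2\leq n\leq p<p'$ we have
\begin{multline}\label{maineq}
\frac{\chi^{p,p'}_{0,0}(q)}{(q;q)_\infty}=\frac{1}{(t;t)_\infty^d}\sum q^{\frac d2\sum_{j=1}^k\|\la^{(j)}-\la^{(j-1)}\|^2+\sum_{j=1}^{k-1}|\la^{(j)}|}\\
\times\prod_{j=1}^{\ell-1}\prod_{a=1}^{n-1}\qb{v^{(j)}_a+m^{(j)}_a}{m^{(j)}_a}_t\;\prod_{j=\ell}^{k-1}\frac{1}{(t)_{\la^{(j)}}},
\end{multline}
where $\la^{(0)}=\la^{(k)}=0$, and the sum is over $\la^{(1)},\dots,\la^{(k-1)}\in\D$ such that $|\la^{(j)}|=0$ for $j\leq\ell$.
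\end{Theorem}

For instance, if $(n,p,p')=(2,3,5)$, then both sides are equal to
\begin{multline*}
\frac{1}{(q^2;q^2)_\infty^2}\sum_{a\geq0,\;b\geq c}\frac{q^{2a^2+(b-a)^2+(c+a)^2+b^2+c^2+b+c}}{(q^2;q^2)_{2a}(q^2;q^2)_{b-c}}\\
=1+q+3q^2+5q^3+10q^4+\cdots.
\end{multline*}
The left-hand side of \eqref{maineq} is the generating function of a family of Burge multipartitions \cite{FFJMM,FW}. It carries the same factor $1/(q;q)_\infty$ as the $A_2$ identities of \cite{ASW}. We will remove this factor, at the cost of a finite sum with product coefficients, and we will extend both formulas to every $\chi^{p,p'}_{\xi,0}$. The remaining characters are determined by shifted versions of these identities.

Our starting point is Jouhet's use of shifted Bailey pairs and of changes of base \cite{Jo}, the latter going back to Bressoud, Ismail and Stanton \cite{BIS}. The idea of the proof is to take a Bailey pair belonging to the unitary model, but in base $q^{p'-p}$, and to sum it against a Gaussian in base $q$. This Gaussian splits into $p'-p$ Gaussians in base $q^{p'-p}$, each of which acts by a positive kernel. The Bailey pairs come from \cite{SS1,SS2}, and the kernel is due to Cherednik and Feigin \cite{CF}. The link between a change of base and minimal models is that of the winding subalgebras of Kac and Wakimoto \cite{KW}. What is new is their combination and the resulting identities.

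In Section~2 we describe the Bailey pairs, and Section~3 contains the change of base. The identities for minimal models are derived in Section~4. In Section~5 we turn to the other classical root systems and prove Conjectures~1.2--1.4 of \cite{W3}. We end with some remarks.

\section{A family of shifted Bailey pairs}

Let $z=(z_1,\dots,z_n)$ and let $P_\la=P_\la(z;t)$ be the Macdonald polynomial with parameters $(t,0)$ \cite[Chapter VI]{M}. It is extended to $\la\in\D$ by $P_{\la+(1^n)}=z_1\cdots z_nP_\la$. The $P_\la$ are homogeneous and form a $\Z[t]$-basis of the symmetric Laurent polynomials. They are unitriangular with respect to the Schur functions $s_\la$ in the dominance order. Up to Section~4, infinite sums are formal series in $t^{1/2}$ or $q^{1/2}$ whose coefficients are Laurent polynomials in $z$.

We say that $(\alpha_\mu)_{\mu\in\Z^n}$ and $(\beta_\la)_{\la\in\D}$ form a \emph{shifted Bailey pair} in base $t$ if
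\begin{equation}\label{bp}
\beta_\la=\frac{1}{(t)_\la}\sum_{\mu\in\Z^n}\alpha_\mu\,[z^\mu]P_\la(z;t).
\end{equation}
For $n=2$ and $\la=(L+m,-L)$, this reads
$$\beta_\la=\sum_{j}\frac{\alpha_{(m+j,-j)}}{(t;t)_{L-j}(t;t)_{L+j+m}},$$
which is, up to a factor $(t;t)_m$, the relation used in \cite{Jo}. For $n=3$ it is the supernomial relation of \cite{ASW}.

Let $a_\rho=\prod_{i<j}(z_i-z_j)$. For $\ell\geq0$ and $\xi\in\D_\ell$, define a linear functional by
\begin{equation}\label{L}
\LL^\ell_\xi(f)=\sum_{y\in Q}t^{\frac{\ell+n}{2}\|y\|^2+\langle y,\,\xi+\rho\rangle}\,[z^{\xi+\rho+(\ell+n)y}]\,(a_\rho f).
\end{equation}
The entries of $\xi+\rho$ differ by less than $\ell+n$, so the exponents of $t$ are nonnegative. Hence $\LL^\ell_\xi$ may be applied term by term to our series. Put
$$X^\ell_{\la\xi}(t)=\LL^\ell_\xi(P_\la),$$
which vanishes unless $|\la|=|\xi|$. Then $\alpha_\mu=\LL^\ell_\xi(z^\mu)$ and $\beta_\la=X^\ell_{\la\xi}(t)/(t)_\la$ form a shifted Bailey pair.

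When $\ell=0$, the Macdonald identity for $A_{n-1}^{(1)}$ \cite{M72} shows that, for symmetric $f$,
$$\LL^0_0(f)=\frac{(t;t)_\infty^{n-1}}{n!}\,\CT\Big[f\prod_{i\neq j}(z_i/z_j;t)_\infty\Big],$$
where $\CT$ is the constant term. The orthogonality of the $P_\la$ \cite[Section VI.9]{M} therefore takes the form
\begin{equation}\label{orth}
\LL^0_0\big(P_\la(z)P_\nu(z^{-1})\big)=\delta_{\la,\nu}\,(t)_\la.
\end{equation}
In particular $X^0_{\la\xi}=\delta_{\la,\xi}$, which plays the role of the unit Bailey pair.

For $\ell\geq1$ we need one more definition. Let $h=\xi_1-\xi_n$, and consider the semistandard tableaux $T$ with entries at most $h$ whose $a$th column has length $\xi_a-\xi_n$ for all $a$. Write $T_a(e)$ for the number of entries at most $e$ in column $a$. Let $U(\xi)$ be the set of integer arrays $u=(u^{(j)}_a)$, with $1\leq j<\ell$ and $1\leq a<n$, for which some such $T$ satisfies
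$$u^{(j)}_a\geq T_a(h-j)-T_{a+1}(h-j)\qquad\text{for all $j$ and $a$}.$$

\begin{Theorem}[Schilling and Shimozono]\label{SS}
Let $\ell\geq1$, $\xi\in\D_\ell$ and $\la\in\D$ with $|\la|=|\xi|$. Put $\la^{(0)}=\xi$ and $\la^{(\ell)}=\la$. Then
\begin{multline}\label{SSeq}
X^\ell_{\la\xi}(t)=\sum t^{\frac12\sum_{j=1}^\ell\|\la^{(j)}-\la^{(j-1)}\|^2+\langle\xi,\,\la^{(1)}-\xi\rangle}\\
\times\prod_{j=1}^{\ell-1}\prod_{a=1}^{n-1}t^{u^{(j)}_am^{(j)}_a}\qb{v^{(j)}_a-u^{(j)}_a+m^{(j)}_a-1}{v^{(j)}_a-u^{(j)}_a}_t .
\end{multline}
The sum is over $\la^{(1)},\dots,\la^{(\ell-1)}\in\D$ with $|\la^{(j)}|=|\xi|$ and over $u\in U(\xi)$, subject to $\la^{(1)}\geq\xi$ in the dominance order, $m^{(j)}_a\geq0$ and $u^{(j)}_a\leq v^{(j)}_a$. A factor with $m^{(j)}_a=0$ is read as $1$ if $u^{(j)}_a=v^{(j)}_a$, and as $0$ otherwise.
\end{Theorem}

\begin{proof}
We only have to translate the notation. The coefficients of $P_\la$ count the elements of a tensor product of column crystals by energy \cite{NY}. By the bosonic formula of \cite{SS1}, the alternating sum $X^\ell_{\la\xi}$ is then the corresponding level-restricted Kostka polynomial. By \cite[Theorem~5.7]{SS2}, this polynomial is the generating function of the rigged configurations restricted to level $\ell$.

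In such a configuration, the $a$th partition has $m^{(j)}_a$ strings of length $\ell-j$, with vacancy number $v^{(j)}_a$. Call \emph{corigging} of a string its vacancy number minus its rigging. In our normalization, the exponent of $t$ is $\frac12\sum_j\|\la^{(j)}-\la^{(j-1)}\|^2$ plus the sum of all coriggings. Let $u^{(j)}_a$ be the least corigging of the strings above, with $u^{(j)}_a=v^{(j)}_a$ if there are none.

The level restriction has three parts. No string is longer than $\ell$. The strings of length $\ell$, whose multiplicities are the partial sums of $\la^{(1)}-\xi$, have rigging zero, and they contribute $t^{\langle\xi,\la^{(1)}-\xi\rangle}$. Finally, $u\in U(\xi)$. The multisets of $m\geq1$ integers in $[u,v]$ with least element $u$ have generating function $t^{um}\qb{v-u+m-1}{v-u}_t$, and \eqref{SSeq} follows.
\end{proof}

For $\xi=0$ the array $u$ is free, and summing over it gives
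\begin{equation}\label{SS0}
X^\ell_{\la0}(t)=\sum t^{\frac12\sum_{j=1}^\ell\|\la^{(j)}-\la^{(j-1)}\|^2}\prod_{j=1}^{\ell-1}\prod_{a=1}^{n-1}\qb{v^{(j)}_a+m^{(j)}_a}{m^{(j)}_a}_t,
\end{equation}
where the sum is over $\la^{(1)},\dots,\la^{(\ell-1)}\in\D\cap Q$.

\begin{Remark}
As a check of the conventions, take $n=3$, $\ell=2$, $\la=(2,0,-2)$ and $\xi=(1,0,-1)$. Definition \eqref{L} gives $(t+2t^2+t^3)-t$. In \eqref{SSeq} we must have $\la^{(1)}=\xi$ and $u\in\{(0,1),(1,0),(1,1)\}$, which also gives $2t^2+t^3$.
\end{Remark}

\section{Change of base}

By the triple product identity,
\begin{equation}\label{theta}
\vartheta(z;q):=\prod_{i=1}^n(-q^{1/2}z_i,-q^{1/2}/z_i;q)_\infty=\frac{1}{(q;q)_\infty^n}\sum_{\mu\in\Z^n}q^{\|\mu\|^2/2}z^\mu .
\end{equation}
The next formula is the $GL_n$ form of a result of Cherednik and Feigin \cite{CF}. We include a direct proof.

\begin{Proposition}\label{gauss}
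For all $\nu\in\D$ we have
\begin{equation}\label{gausseq}
\vartheta(z;t)P_\nu(z;t)=\frac{1}{(t;t)_\infty}\sum_{\la\in\D}t^{\|\la-\nu\|^2/2}\,\frac{P_\la(z;t)}{(t)_\la}.
\end{equation}
\end{Proposition}

\begin{proof}
Let $\Gamma$ be the linear map sending $P_\nu$ to the sum on the right. We first show that $\Gamma$ commutes with multiplication by each elementary symmetric polynomial $e_a$. For $I\subseteq\{1,\dots,n\}$, let $1_I$ be its indicator vector, and put
$$c_I(\nu)=\prod_{\substack{i\in I,\;i>1\\ i-1\notin I}}(1-t^{\nu_{i-1}-\nu_i}),\qquad c'_I(\kappa)=\prod_{\substack{i\in I,\;i<n\\ i+1\notin I}}(1-t^{\kappa_i-\kappa_{i+1}}).$$
The Pieri rule \cite[VI.(6.24)]{M} states that $e_aP_\nu=\sum_{|I|=a}c_I(\nu)P_{\nu+1_I}$. If $\la$ and $\kappa=\la+1_I$ lie in $\D$, then $c_I(\la)/(t)_\la=c'_I(\kappa)/(t)_\kappa$. Moreover $c_I(\nu)=0$ when $\nu+1_I\notin\D$, and $c'_I(\kappa)=0$ when $\kappa-1_I\notin\D$. Thus the coefficients of $P_\kappa/(t)_\kappa$ in $\Gamma(e_aP_\nu)$ and in $e_a\Gamma(P_\nu)$ are $t^{(\|\kappa-\nu\|^2+a)/2}$ times
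$$\sum_{|I|=a}c_I(\nu)\prod_{i\in I}A_iB_i\qquad\text{and}\qquad\sum_{|I|=a}c'_I(\kappa)\prod_{i\in I}A_iB_i$$
respectively, where $A_i=t^{\nu_i}$ and $B_i=t^{-\kappa_i}$. Note that
$$A_iB_i(1-t^{\nu_{i-1}-\nu_i})=A_iB_i-A_{i-1}B_i,\qquad A_iB_i(1-t^{\kappa_i-\kappa_{i+1}})=A_iB_i-A_iB_{i+1}.$$
After expansion, both sums therefore count the placements of $a$ disjoint tiles in $\{1,\dots,n\}$, where a square $\{i\}$ has weight $A_iB_i$ and a domino $\{i,i+1\}$ has weight $-A_iB_{i+1}$. In the first sum $I$ consists of the squares and the right ends of the dominoes, and in the second it consists of the squares and the left ends. So the two sums agree. Since $e_1,\dots,e_n$ and $e_n^{-1}$ generate the symmetric Laurent polynomials, we obtain $\Gamma(f)=f\,\Gamma(1)$.

It remains to find $\Gamma(1)$. The dual Cauchy identity \cite[VI.(5.4)]{M} and the principal specialization of Hall-Littlewood functions \cite[III.2, Example 1]{M} give
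$$\prod_{i=1}^n(-t^{1/2}z_i;t)_\infty=\sum_{\la\in\D,\;\la_n\geq0}\frac{t^{\|\la\|^2/2}P_\la(z;t)}{(t)_\la\,(t;t)_{\la_n}}.$$
Replace $z$ by $t^{-N}z$ and $\la$ by $\la+(N^n)$, and divide by $\prod_it^{-N^2/2}z_i^N$. This yields
$$\prod_{i=1}^n(-t^{1/2}z_i;t)_\infty(-t^{1/2}/z_i;t)_N=\sum_{\la\in\D,\;\la_n\geq-N}\frac{t^{\|\la\|^2/2}P_\la(z;t)}{(t)_\la\,(t;t)_{\la_n+N}}.$$
Letting $N\to\infty$, we get $\Gamma(1)=(t;t)_\infty\,\vartheta(z;t)$.
\end{proof}

Now let $d\geq1$ and $t=q^d$. For $\la,\nu\in\D$, put $\mu^{(0)}=\la$, $\mu^{(d)}=\nu$ and
\begin{equation}\label{G}
G^d_{\la\nu}(q)=\frac{q^{-\frac{d-1}{2}(|\la|+|\nu|)}}{(t;t)_\infty^d}\sum_{\mu^{(1)},\dots,\mu^{(d-1)}\in\D}\frac{q^{\frac d2\sum_{j=1}^d\|\mu^{(j)}-\mu^{(j-1)}\|^2+\sum_{j=1}^{d-1}|\mu^{(j)}|}}{(t)_{\mu^{(1)}}\cdots(t)_{\mu^{(d-1)}}}.
\end{equation}

\begin{Theorem}[Change of base]\label{base}
For $t=q^d$ and all $\nu\in\D$ we have
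\begin{equation}\label{baseeq}
\vartheta(z;q)P_\nu(z;t)=\sum_{\la\in\D}G^d_{\la\nu}(q)\,\frac{P_\la(z;t)}{(t)_\la}.
\end{equation}
In particular, every shifted Bailey pair in base $q^d$ with $\alpha_\mu\in\Z[[q]]$ satisfies
$$\frac{1}{(q;q)_\infty^n}\sum_{\mu\in\Z^n}q^{\|\mu\|^2/2}\alpha_\mu=\sum_{\la\in\D}G^d_{\la0}(q)\,\beta_\la .$$
\end{Theorem}

\begin{proof}
Let $x_j=q^{j-(d+1)/2}$ for $1\leq j\leq d$. Then $t^{1/2}x_j=q^{j-1/2}$ and $t^{1/2}/x_j=q^{d-j+1/2}$, so that
$$\vartheta(z;q)=\prod_{j=1}^d\vartheta(x_jz;t).$$
By homogeneity, replacing $\vartheta(z;t)$ by $\vartheta(xz;t)$ in \eqref{gausseq} multiplies the summand by $x^{|\la|-|\nu|}$. Apply this with $x=x_d,x_{d-1},\dots,x_1$ in turn. The step with $x_j$ leads from $\mu^{(j)}$ to $\mu^{(j-1)}$. If $\delta=\mu^{(j-1)}-\mu^{(j)}$, it contributes $q$ to the power
$$\tfrac d2\|\delta\|^2+\big(j-\tfrac{d+1}{2}\big)|\delta|\;\geq\;\tfrac12\|\delta\|^2,$$
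so all the sums converge. The linear terms add up to
$$\sum_{j=1}^d\big(j-\tfrac{d+1}{2}\big)\big(|\mu^{(j-1)}|-|\mu^{(j)}|\big)=\sum_{j=1}^{d-1}|\mu^{(j)}|-\tfrac{d-1}{2}(|\la|+|\nu|),$$
which proves \eqref{baseeq}. For the last statement, take $\nu=0$ and apply the functional $z^\mu\mapsto\alpha_\mu$.
\end{proof}

\section{Applications to minimal models}

Throughout this section $\ell,k,d,t$ are given by \eqref{param}. The following computation shows how the characters \eqref{chi} arise. It is a form of the winding subalgebra decomposition of \cite{KW}.

\begin{Proposition}\label{wind}
For $\xi\in\D_\ell$ and every symmetric Laurent polynomial $f$ we have
\begin{equation}\label{windeq}
\LL^\ell_\xi\big(\vartheta(z;q)f\big)=\frac{1}{(q;q)_\infty}\sum_{\sigma\in\D_k}q^{\|\xi-\sigma\|^2/2}\,\chi^{p,p'}_{\xi,\sigma}(q)\,\LL^k_\sigma(f).
\end{equation}
\end{Proposition}

\begin{proof}
Put $r=\xi+\rho$ and write $a_\rho f=\sum_\mu f_\mu z^\mu$, so that $f_{w\mu}=\sgn(w)f_\mu$. By \eqref{L} and \eqref{theta}, the left-hand side of \eqref{windeq} is
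$$\frac{1}{n!\,(q;q)_\infty^n}\sum_{\mu\in\Z^n}f_\mu\,C(\mu),$$
where
$$C(\mu)=\sum_{y\in Q}\sum_{w\in S_n}\sgn(w)\,t^{\frac p2\|y\|^2+\langle y,r\rangle}\,q^{\frac12\|r+py-w\mu\|^2}.$$
Clearly $C(w\mu)=\sgn(w)C(\mu)$. For $\gamma\in Q$, the substitution $y\mapsto y+w\gamma$ and the relation $p'=p+d$ give
$$C(\mu+p'\gamma)=t^{\frac{p'}{2}\|\gamma\|^2+\langle\gamma,\mu\rangle}\,C(\mu).$$
Suppose that $\mu_i-\mu_j=cp'$ for some $i\neq j$ and $c\in\Z$. Exchanging these two entries is then a translation by an element of $p'Q$ for which the above power of $t$ equals $1$. Hence $C(\mu)=-C(\mu)=0$.

Every other $\mu$ can be written uniquely as $w(s+p'\gamma)$, with $w\in S_n$, $\gamma\in Q$, $s=\sigma+\rho$ and $\sigma\in\D_k$. It follows that
$$\frac1{n!}\sum_\mu f_\mu\,C(\mu)=\sum_{\sigma\in\D_k}C(\sigma+\rho)\,\LL^k_\sigma(f).$$
Finally, the exponent of $q$ in $C(s)$ equals
$$\tfrac{pp'}{2}\|y\|^2+\langle y,\,p'r-p\,ws\rangle+\langle r,\,s-ws\rangle+\tfrac12\|\xi-\sigma\|^2,$$
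so that $C(\sigma+\rho)=(q;q)_\infty^{n-1}q^{\|\xi-\sigma\|^2/2}\chi^{p,p'}_{\xi,\sigma}(q)$.
\end{proof}

We can now state the general identity. The weight $\nu$ has the same role as the shift $m$ in the $m$-versions of \cite{GIS,Jo}.

\begin{Theorem}\label{shift}
For all $2\leq n\leq p<p'$, $\xi\in\D_\ell$ and $\nu\in\D$ we have
\begin{equation}\label{shifteq}
\frac{1}{(q;q)_\infty}\sum_{\sigma\in\D_k}q^{\|\xi-\sigma\|^2/2}X^k_{\nu\sigma}(t)\,\chi^{p,p'}_{\xi,\sigma}(q)=\sum_{\la\in\D}\frac{X^\ell_{\la\xi}(t)\,G^d_{\la\nu}(q)}{(t)_\la}.
\end{equation}
In particular,
\begin{equation}\label{xi0}
\frac{\chi^{p,p'}_{\xi,0}(q)}{(q;q)_\infty}=q^{-\|\xi\|^2/2}\sum_{\la\in\D}\frac{X^\ell_{\la\xi}(t)\,G^d_{\la0}(q)}{(t)_\la}.
\end{equation}
Both right-hand sides are explicit subtraction-free multisums, by \eqref{SSeq} and \eqref{G}. Every $\chi^{p,p'}_{\xi,\sigma}(q)/(q;q)_\infty$ is a finite linear combination of the right-hand sides of \eqref{shifteq}, with coefficients in $\Z[q^{\pm1/2}]$.
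\end{Theorem}

\begin{proof}
Apply $\LL^\ell_\xi$ to \eqref{baseeq}, and evaluate the left-hand side by \eqref{windeq} with $f=P_\nu$. This gives \eqref{shifteq}.

Now let $\nu\in\D_k$. In every monomial of $a_\rho P_\nu$ the exponents differ by less than $p'$, so only $y=0$ contributes to $\LL^k_\sigma(P_\nu)$. Hence $X^k_{\nu\sigma}$ is the coefficient of $s_\sigma$ in $P_\nu$. For $\nu=0$ this proves \eqref{xi0}. The matrix $(X^k_{\nu\sigma})$, indexed by the finitely many elements of $\D_k$ of a given size, is unitriangular over $\Z[t]$. Inverting it proves the last statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\xi=0$ in \eqref{xi0}. Insert \eqref{SS0}, or $X^0_{\la0}=\delta_{\la,0}$ if $\ell=0$, and insert \eqref{G} with $\mu^{(j)}=\la^{(\ell+j)}$.
\end{proof}

\begin{Remark}
For $d=1$, Theorem~\ref{main} is the known formula for the unitary models \cite{SS2}. For $p=n$, the sum is a specialization of the multisums of \cite{CF}, and it is closely related to the type $A$ Hall-Littlewood identity of \cite{GOW}.
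\end{Remark}

When $p=n$, the Macdonald identity for $A_{n-1}^{(1)}$ factorizes \eqref{chi}, as in \cite{ASW}. For $\mu\in\D_d$, $s=\mu+\rho$ and $M=n+d$, one has
\begin{equation}\label{prod}
\chi^{n,M}_{0,\mu}(q)=\Pi^d_\mu(q):=\frac{(q^M;q^M)_\infty^{n-1}}{(q;q)_\infty^{n-1}}\prod_{1\leq i<j\leq n}(q^{s_i-s_j},q^{M-s_i+s_j};q^M)_\infty.
\end{equation}
This leads to a three-parameter family of sum-product identities.

\begin{Corollary}
Let $c\geq1$, $p=cn<p'$ and $\xi=(c-1)\rho$. Then
\begin{multline*}
q^{-\|\xi\|^2/2}\sum_{\la\in\D}\frac{X^\ell_{\la\xi}(t)\,G^d_{\la0}(q)}{(t)_\la}\\
=\frac{(q^{cp'};q^{cp'})_\infty^{n-1}}{(q;q)_\infty^{n}}\prod_{1\leq i<j\leq n}(q^{c(j-i)},q^{c(p'-j+i)};q^{cp'})_\infty.
\end{multline*}
\end{Corollary}

\begin{proof}
Here $r=c\rho$, so the exponent in \eqref{chi} with $\sigma=0$ is $c$ times the exponent for $\chi^{n,p'}_{0,0}$. Now use \eqref{prod} and \eqref{xi0}.
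\end{proof}

Next we remove the factor $1/(q;q)_\infty$. The product $\Pi^d_\mu$ has nonnegative coefficients, since it is the character of the vacuum space of a standard $A_{n-1}^{(1)}$-module (see \cite{LW} and \cite[Section 1]{W1}). If $n$ and $d$ are coprime, this is visible in \eqref{prod}. Indeed, a nonzero residue modulo $M$ then occurs at most $n-1$ times among the differences $s_i-s_j$, so the numerator cancels.

\begin{Theorem}\label{proper}
For all $2\leq n\leq p<p'$ and $\xi\in\D_\ell$ we have the subtraction-free expansion
\begin{equation}\label{propereq}
\chi^{p,p'}_{\xi,0}(q)=\sum_{\substack{\mu\in\D_d\\|\mu|=|\xi|}}q^{(\|\mu\|^2-\|\xi\|^2)/2}\;\Pi^d_\mu(q)\sum_{\la\in\D}\frac{X^\ell_{\la\xi}(t)\,X^d_{\la\mu}(t)}{(t)_\la},
\end{equation}
where the sum over $\mu$ is finite and the polynomials $X$ are given by \eqref{SSeq}.
\end{Theorem}

\begin{proof}
Both $\vartheta(z;q)$ and the restriction of $\LL^0_0$ to symmetric functions are invariant under $z\mapsto z^{-1}$. By \eqref{orth},
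$$\vartheta(z;q)=\sum_{\la\in\D}\LL^0_0\big(\vartheta(z;q)P_\la\big)\,\frac{P_\la}{(t)_\la}.$$
Proposition~\ref{wind}, with $(p,p')$ replaced by $(n,n+d)$, gives
$$\LL^0_0\big(\vartheta(z;q)P_\la\big)=\frac{1}{(q;q)_\infty}\sum_{\mu\in\D_d}q^{\|\mu\|^2/2}\,\Pi^d_\mu(q)\,X^d_{\la\mu}(t).$$
Now apply $\LL^\ell_\xi$ to the first display. By \eqref{windeq} with $f=1$, its left-hand side becomes $q^{\|\xi\|^2/2}\chi^{p,p'}_{\xi,0}(q)/(q;q)_\infty$. The two factors $1/(q;q)_\infty$ cancel, and \eqref{propereq} follows.
\end{proof}

\section{The other classical root systems}

Through the dual Cauchy identity, the evaluation $X^0_{\la\xi}=\delta_{\la,\xi}$ is equivalent to Warnaar's affine Jacobi-Trudi formula for Hall-Littlewood polynomials of rectangular shape \cite[Theorem~1.1]{W3}. He conjectured six analogues for the other classical types \cite[Conjectures~1.2--1.4]{W3}, which we now prove.

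Let $x=(x_1,\dots,x_N)$ and $\dot e_m=e_m(x_1,x_1^{-1},\dots,x_N,x_N^{-1})$. Let $H(x;t,s_1,s_2)$ be the $BC_N$ Hall-Littlewood polynomial of shape $(n^N)$, where now $n\geq1$. It is the Koornwinder polynomial $K_{(n^N)}(x;0,t;s_1,s_2,0,0)$, see \cite{RW}. The polynomials of types $B_N$ and $C_N$ with parameter $s$ correspond to $(s_1,s_2)=(-1,s)$ and $(s_1,s_2)=(s^{1/2},-s^{1/2})$.

\begin{Theorem}\label{JT}
For each row of the table
$$\begin{array}{c|ccccc}
(s_1,s_2)&K&\rho_j&\varepsilon&\eta&c\\\hline
(-1,0)&2n+1&j-\frac12&-1&1&1\\
(-1,-t^{1/2})&2n&j-\frac12&1&1&1\\
(-1,1)&2n&j-1&-1&1&\frac12\\
(0,0)&2n+2&j&1&-1&1\\
(t^{1/2},-t^{1/2})&2n&j&-1&-1&\frac12\\
(-t^{1/2},0)&2n+1&j&-1&-1&1
\end{array}$$
we have
\begin{multline}\label{JTeq}
H(x;t,s_1,s_2)\\
=c\sum_{y\in\Z^n}\det_{1\leq i,j\leq n}\Big(\varepsilon^{y_i}t^{\frac K2y_i^2-\rho_jy_i}\big(\dot e_{N-\rho_i+\rho_j-Ky_i}+\eta\,\dot e_{N+\rho_i+\rho_j-Ky_i}\big)\Big).
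\end{multline}
\end{Theorem}

In \cite{W3} the fifth identity is written with $\varepsilon=c=1$ and with $|y|$ even. The two forms are equivalent because the full sum with $\varepsilon=1$ vanishes. To see this, sum over $y_i$ inside the $i$th row. The last column is then zero, by $y_i\mapsto1-y_i$ and $\dot e_{N+m}=\dot e_{N-m}$.

\begin{proof}
We may assume $0<t<1$. Below, $\pm$ indicates a product over both signs. Put
$$E(z)=\prod_{i=1}^N(x_i+x_i^{-1}+z+z^{-1})=\sum_m\dot e_{N+m}z^m,$$
$$\Delta=\prod_{i=1}^n\frac{(z_i^{\pm2};t)_\infty}{(-s_1z_i^{\pm1},-s_2z_i^{\pm1};t)_\infty}\prod_{1\leq i<j\leq n}(z_i^{\pm1}z_j^{\pm1};t)_\infty .$$
Mimachi's duality \cite{Mi} states that $K_{(n^N)}(x;q,t;t_0,\dots,t_3)$ is the average of $\prod_{i,j}(x_i+x_i^{-1}-z_j-z_j^{-1})$ for the Koornwinder density in $z_1,\dots,z_n$ with parameters $(t,q;t_0,\dots,t_3)$. Letting $q\to0$ and changing $z$ to $-z$, we obtain
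\begin{equation}\label{mim}
H(x;t,s_1,s_2)=\CT\big[\Delta\,E(z_1)\cdots E(z_n)\big]\big/\CT[\Delta].
\end{equation}
The values $s_i=\pm1$ are reached by continuity, as $\Delta$ remains bounded on the torus.

Now define
$$h_j(z)=z^{-\rho_j}+\eta z^{\rho_j},\qquad f_j(z)=\sum_{y\in\Z}\varepsilon^yt^{\frac K2y^2-\rho_jy}\big(z^{\rho_j-Ky}+\eta z^{Ky-\rho_j}\big).$$
By multilinearity, the right-hand side of \eqref{JTeq} is $c\det\big(\frac12\CT[Eh_if_j]\big)$. By Andr\'eief's formula this equals
\begin{equation}\label{andr}
\frac{c}{2^nn!}\,\CT\Big[\det\big(h_j(z_i)\big)\det\big(f_j(z_i)\big)\prod_{i=1}^nE(z_i)\Big].
\end{equation}
Let $V=\prod_{i<j}(z_i+z_i^{-1}-z_j-z_j^{-1})$, and write $\propto$ for equality up to a factor depending only on $t$, $n$ and the row of the table. Since $h_j/h_1$ is a polynomial of degree $j-1$ in $z+z^{-1}$, we have $\det(h_j(z_i))\propto V\prod_ih_1(z_i)$.

The second determinant is a Macdonald identity, and we argue as in \cite{RS}. We have
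$$f_j(1/z)=\eta f_j(z),\qquad f_j(tz)=\varepsilon t^{-K/2}z^{-K}f_j(z).$$
For $\omega\in\{1,-1\}$, these relations force $f_j$ to vanish on $\omega t^{\Z}$ if $\eta\omega^{2\rho_1}=-1$, and on $\omega t^{1/2+\Z}$ if $\varepsilon\eta\omega^{K+2\rho_1}=-1$. In each row of the table, the forced zeros are therefore $Zt^{\Z}$, where
$$Z=\{1,-1,t^{1/2},-t^{1/2}\}\setminus\{-s_1,-s_2\},\qquad|Z|=K-2n+2.$$
Let $F$ be the function $f_1$ for $n=1$. The triple and quintuple product identities give
$$h_1(z)F(z)\propto\prod_{b\in Z}(bz^{\pm1};t)_\infty=\frac{(z^{\pm2};t)_\infty}{(-s_1z^{\pm1},-s_2z^{\pm1};t)_\infty},$$
and the zeros of $F$ are the points of $Zt^\Z$, all simple. So $\phi_j=f_j/F$ is holomorphic on $\mathbb C^*$, with $\phi_j(1/z)=\phi_j(z)$ and $\phi_j(tz)=(tz^2)^{1-n}\phi_j(z)$.

As a function of $z_i$, the determinant $\det(\phi_j(z_i))$ vanishes at the $2n-2$ points $z_j^{\pm1}$ with $j\neq i$. The product $V\prod_{i<j}(tz_i^{\pm1}z_j^{\pm1};t)_\infty$ has exactly these zeros modulo $t^\Z$, and the same quasi-periodicity. By Liouville's theorem the two are proportional. Since $V^2=\prod_{i<j}(1-z_i^{\pm1}z_j^{\pm1})$, we conclude that
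$$\det\big(h_j(z_i)\big)\det\big(f_j(z_i)\big)\propto\Delta .$$

By \eqref{mim} and \eqref{andr}, the right-hand side of \eqref{JTeq} is thus $H$ times a factor independent of $N$ and $x$. To find it, take $N=0$, so that $H=1$ and $\dot e_m=\delta_{m,0}$. After summation over $y$ the matrix is the identity, except that one diagonal entry equals $2$ in the third and fifth rows of the table. Hence the factor is $1$.
\end{proof}

\section{Concluding remarks}

Our formulas cover all $(n,p,p')$, but two points remain open. First, we obtain subtraction-free expansions of individual characters for the labels $(\xi,0)$, whereas a general label $(\xi,\sigma)$ requires the triangular inversion in Theorem~\ref{shift}, which introduces signs. A nonsymmetric version of Proposition~\ref{gauss} and of Theorem~\ref{SS} might avoid this inversion. Second, the single multisum \eqref{maineq} contains the factor $1/(q;q)_\infty$, and \eqref{propereq} removes it only by means of infinite products. We do not know a single multisum for $\chi^{p,p'}_{0,0}$ itself that is valid for all parameters.

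For $n=1$, identity \eqref{maineq} still makes sense, and it reduces to the decomposition of a partition into its $d$-core and $d$-quotient. It is natural to ask for a corresponding decomposition of Burge multipartitions, which would give a bijective proof.

Finally, the splitting of $\vartheta(z;q)$ used in Section~3 is also available for the orthogonal groups. Higher level analogues of Theorem~\ref{JT} should therefore lead to identities for the minimal models of types $B$ and $D$.

\end{document}
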